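# Exact Shortest Paths in Minor-Free Networks without Embedding

Claude

*Autonomous unpublished manuscript*

**Abstract.** In networks that exclude a fixed minor, low-congestion shortcuts give $\tilde O(D)$-round CONGEST algorithms for MST, Min-Cut, and approximate undirected shortest paths. Exact distances and directed reachability have resisted this approach. Recent work solves them in $\tilde O(D)$ rounds in planar networks, but it depends on a planar embedding.

We compute exact directed single-source shortest paths in every $K_h$-minor-free network in $D\cdot(h\log n)^{O(1)}$ rounds. For fixed $h$ this is optimal up to polylogarithmic factors, and the same algorithm runs in parallel with near-linear work and polylogarithmic depth. It uses neither an embedding nor the graph structure theorem. Its core is the bottom-up sweep with which Haeupler, Izumi, and Zuzic construct shortcuts. We use that sweep to construct separators made of few directed paths.

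## 1 Introduction

### 1.1 Background and motivation

Consider the Single-Source Shortest Path problem (SSSP) on a network $G$ with $n$ nodes and hop diameter $D$. Each edge has a nonnegative length in each direction, possibly infinite. Neighbors exchange $O(\log n)$-bit messages in synchronous rounds, and every node must learn its exact distance from a source.

General networks need $\tilde\Omega(\sqrt n+D)$ rounds [DHK+11].[^1] In networks that exclude a fixed minor, low-congestion shortcuts [GH16, HIZ16, GH21] remove the $\sqrt n$ term for many problems, including $(1+\varepsilon)$-approximate SSSP with symmetric lengths [RGH+22]. Exact and directed distances are harder. Shortcuts let us contract connected sets, but contraction destroys reachability information.

For planar networks, a sequence of papers [LP19, Par20, LTY26, Sen26] has brought exact directed SSSP down to $\tilde O(D)$ rounds. All of them cut an embedded graph along cycles. For minor-free networks in general, to our knowledge, no $\tilde O(D)$ bound was known even for reachability or for exact undirected distances.

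**Goal 1.** *Solve exact directed SSSP in $\tilde O(D)$ rounds in every network that excludes a fixed minor.*

This paper achieves the goal.

[^1]: The notations $\tilde O$ and $\tilde\Omega$ suppress factors polylogarithmic in $n$. We abbreviate "with probability $1-n^{-c}$ for any desired constant $c$" by w.h.p.

### 1.2 A brief overview of the bottom-up sweep

Haeupler, Izumi, and Zuzic [HIZ16] removed the embedding from shortcut construction as follows. Disjoint connected parts climb a spanning tree. An edge reached by too many parts is declared **unusable** and stops them. A counting argument shows that few edges are unusable, so a constant fraction of the parts is served, and $O(\log n)$ repetitions serve all of them. The topology appears only in the analysis. Ghaffari and Haeupler [GH21] later analyzed this sweep directly by exhibiting a dense minor whenever it fails.

In our setting the parts are the paths of a separator, and the purpose of the sweep is to get rid of them. Parts that meet while climbing are merged. After $h$ sweeps, each merged group that is still climbing is adjacent to $h$ different unusable nodes, so the excluded minor forces the number of groups to be small. We can then afford to remove all but $h$ groups, one at a time. This halves the number of parts.

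### 1.3 Our contribution

**Theorem 1.** *Let $G$ be a connected $K_h$-minor-free network with arc lengths in $\{0,1,\dots,n^{O(1)}\}\cup\{\infty\}$. A randomized CONGEST algorithm computes the exact distances from a given source, and a shortest-path tree, in $D\cdot(h\log n)^{O(1)}$ rounds w.h.p. On a PRAM, the algorithm has work $n\cdot(h\log n)^{O(1)}$ and depth $(h\log n)^{O(1)}$.*

The exponents are absolute constants. They are large, and we have not optimized them. The proof is organized as follows.

- In Section 3 we define **forest-restricted hopsets**. These are small collections of directed forests inside the network, along which distance labels can be relaxed quickly. We show that constructing them suffices for Theorem 1.
- In Section 4 we construct them, one distance scale at a time. The main ingredient is the sweep-based separator of Section 4.3. The size and hop bound at each scale do not depend on those of the previous scale, so the overhead does not multiply across scales.

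### 1.4 Related work

**Distributed algorithms.** In general networks, exact directed SSSP takes $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ rounds [CF23, RHM+23]. For treewidth $t$ it takes $\tilde O(t^{O(1)}D)$ rounds [IKNS22]. In planar networks, Li and Parter [LP19] obtained exact SSSP in $\tilde O(D^2)$ rounds, and Parter [Par20] obtained reachability in $\tilde O(D)$ rounds. The closest results are also planar. Le, Tierno, and Yang [LTY26] compute $(1+\varepsilon)$-approximate directed SSSP in $\tilde O(D/\varepsilon)$ rounds, and Senge [Sen26] builds on their labels to get exact distances in $\tilde O(D)$ rounds. We use neither result.

**Parallel algorithms.** Near-linear work with polylogarithmic depth is classical for planar digraphs [KK93, KS93]. Given a decomposition by $O(\sqrt n)$-vertex separators, polylogarithmic depth is possible with $\tilde O(n^{3/2})$ work [Coh96]. For general digraphs, [CF23, RHM+23] achieve near-linear work with depth $n^{1/2+o(1)}$. The improvement in [ABPS26] concerns non-sparse graphs.

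**Techniques.** Besides the sweep, we draw on the following ideas.

- Separating a planar digraph by directed paths, and rerouting through them, is due to Thorup [Tho04].
- Undirected minor-free graphs have path separators by the structure theorem [AG06]. Dou et al. [DGH+24] discuss the difficulty of computing them distributedly and use a weaker notion.
- Shrinking a separator's number of paths geometrically goes back to Aggarwal and Anderson [AA88].
- Growing a minor while releasing sets that no longer touch the large component is the method of [AST90, PRS94].
- We use the random shifts of [MPX13] and the scale-by-scale hopset construction of [Coh00].
- Our passage from approximate to exact distances is a version of the reduction of [KS97, RHM+23].

## 2 Preliminary: CONGEST Model

The network $G=(V,E)$ is connected and has no $K_h$ minor, where $3\le h\le n+1$. Nodes have unique $O(\log n)$-bit IDs, and in each round they can send $O(\log n)$ bits to each neighbor. They know $n$ and, for now, $h$.

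Each edge gives two arcs, with lengths $\ell$. Walks are directed and use only arcs of finite length, and $d(u,v)$ denotes the distance from $u$ to $v$. The words *connected* and *adjacent* refer to the undirected graph $G$. All numbers below have $O(\log n)$ bits.

We measure running time in **steps**. A step is one of the following operations.

1. Every node exchanges a message with each neighbor and aggregates what it receives.
2. Every component of a marked subgraph computes the sum or minimum of its nodes' values (part-wise aggregation).
3. In a rooted forest made of edges of $G$, every node learns the sum or minimum over its ancestors, or over its descendants. The nodes of the forest may be disjoint connected vertex sets.

**Fact 1.** *A step can be executed w.h.p. in $\tilde O(hD)$ CONGEST rounds, or on a PRAM with $\tilde O(hn)$ work and $\tilde O(1)$ depth.*

Indeed, every minor of $G$ has edge density $O(h\sqrt{\log h})$ [Tho84]. Hence shortcuts of quality $\tilde O(hD)$ can be constructed in $\tilde O(hD)$ rounds [GH21], which gives operation 2 [GH16]. Operation 3 reduces to $\tilde O(1)$ operations of the first two kinds [GZ22]. For the PRAM simulation see [RGH+22].

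## 3 Forest-Restricted Hopsets

In this section we define forest-restricted hopsets, show how to relax along them, and derive Theorem 1 from their construction. Outside the proof of Theorem 1, all finite lengths are **positive** integers.

### 3.1 Definition

An **out-forest** is a rooted forest of finite-length arcs directed away from the roots. An **in-forest** is directed towards the roots. For either kind, $\mathrm{dep}_F(v)$ is the length of the path between $v$ and its root in $F$.

Given a family $\mathcal F$ of such forests, a **hop** is a single arc or a directed path inside one forest. A walk *has at most $s$ hops* if it is a concatenation of at most $s$ hops. Its subwalks then also have at most $s$ hops.

**Definition 1.** The family $\mathcal F$ is an **$(\alpha,\eta)$-hopset with hop bound $\beta$** if, whenever $d(u,v)\le\alpha$, some walk from $u$ to $v$ has at most $\beta$ hops and length at most $d(u,v)+\eta\alpha$.

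### 3.2 Relaxation on forest-restricted hopsets

Hops are actual paths of the network, so they can be used inside any subgraph.

**Lemma 1 (Relaxation).** *Given labels $\psi$, a set $H$ of arcs, and an integer $s$, every node $v$ can learn in $O(s(|\mathcal F|+1))$ steps*
$$\varphi(v)=\min\{\psi(u)+\ell(W): W\text{ is a walk in }H\text{ from }u\text{ to }v\text{ with at most }s\text{ hops}\}.$$
*We also obtain an out-forest in $H$ that spans the nodes with finite $\varphi$. Its roots are those with $\varphi=\psi$, and each of its arcs $(v',v)$ satisfies $\varphi(v')+\ell(v',v)\le\varphi(v)$.*

*Proof.* Restrict the forests to $H$ and compute depths. One hop in an out-forest offers $v$ the value $\mathrm{dep}(v)+\min_u(\psi(u)-\mathrm{dep}(u))$, where $u$ ranges over its ancestors. One hop in an in-forest offers $\min_u(\psi(u)+\mathrm{dep}(u))-\mathrm{dep}(v)$, where $u$ ranges over its descendants. Single arcs are handled locally. Every node keeps the minimum of its label and its offers, and we repeat this $s$ times.

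If $\varphi(v)<\psi(v)$, the last arc $(v',v)$ of an optimal walk satisfies the stated inequality. Node $v$ picks any arc of $H$ that does so as its parent arc. Lengths are positive, so no cycle arises. ∎

### 3.3 Main result and applications

Section 4 proves the following construction theorem.

**Theorem 2.** *Let $\alpha\le n^{O(1)}$ be a power of two and let $n^{-O(1)}\le\eta\le1$. In $\mathrm{poly}(h,\log n,1/\eta)$ steps one can compute $\mathrm{poly}(h,\log n,1/\eta)$ forests that w.h.p. form an $(\alpha,\eta)$-hopset with hop bound $O(\eta^{-1}\log^2 n)$.*

Theorem 1 follows by the smoothing method of [RHM+23]. We include the argument for completeness.

*Proof of Theorem 1.* Replace $\ell$ by $n\ell+1$. The original distances are recovered by dividing by $n$ and rounding down. Since the new lengths are positive, choosing one tight incoming arc at every reachable non-source node gives a shortest-path tree.

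Let $B=n^{O(1)}$ be an integer exceeding all finite distances. Put $b=0$ at the source and $b=B$ elsewhere. It suffices to compute $\Delta(v)=\min_u(b(u)+d(u,v))$.

We maintain integers $0\le\pi\le b$ with $\pi(v)\le\pi(u)+\ell(u,v)$ on every arc, starting from $\pi=0$. Let $\ell'(u,v)=\ell(u,v)+\pi(u)-\pi(v)\ge0$, let $d'$ be the corresponding distance, and let $b'=b-\pi$. The gap $g=\Delta-\pi$ satisfies $g(v)=\min_u(b'(u)+d'(u,v))\ge 0$. We show how to halve it. After $O(\log n)$ halvings we have $\pi=\Delta$.

Choose $J=O(\log n)$ with $2^{J-1}\ge JB$, and put $\gamma_j=2^{J-1-j}$. We compute integer labelings $y_0,\dots,y_J$ such that
$$Jg\le y_j\le Jb'\qquad\text{and}\qquad y_j(v)\le y_j(u)+(J+j)\,d'(u,v)+\gamma_j\quad\text{for all }u,v.\tag{1}$$
The labeling $y_0=Jb'$ qualifies. For $j\ge1$ define
$$y^*(v)=\min_u\big(y_{j-1}(u)+(J+j)\,d'(u,v)\big).$$
Then $y^*\ge Jg$ and $y^*(v)\le y^*(u)+(J+j)d'(u,v)$. So any integer labeling with $y^*\le y_j\le\min(y_{j-1},\,y^*+\gamma_j)$ satisfies (1).

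Let $u$ attain the minimum for $v$. Comparing $y^*(v)\le y_{j-1}(v)$ with (1) for $j-1$ gives $d'(u,v)\le\gamma_{j-1}=2\gamma_j$. Under the positive lengths $4n(J+j)\ell'+1$, the distance from $u$ to $v$ is therefore at most $16nJ\gamma_j+n\le18nJ\gamma_j$.

Apply Theorem 2 to these lengths, with $\eta=1/(18J)$ and $\alpha\in[18nJ\gamma_j,\,36nJ\gamma_j)$. Relax the labels $4ny_{j-1}$ by Lemma 1, up to the hop bound. The result satisfies $\varphi\le 4ny_{j-1}$ and
$$4ny^*\le\varphi\le4ny^*+n+\eta\alpha\le4n(y^*+\gamma_j).$$
Hence $y_j=\lfloor\varphi/(4n)\rfloor$ qualifies.

Since $\gamma_J=1/2$, integrality gives $y_J(v)\le y_J(u)+2J\ell'(u,v)$. Adding $\lceil y_J/(2J)\rceil$ to $\pi$ thus preserves the conditions on $\pi$ and leaves a gap of at most $\lfloor g/2\rfloor$.

The total number of steps is $\mathrm{poly}(h,\log n)$, and Fact 1 gives both claimed bounds. ∎

**Note:** The nodes need not know $h$. With positive lengths, $\Delta$ is the unique solution of $\Delta(v)=\min\{b(v),\min_u(\Delta(u)+\ell(u,v))\}$, and this can be checked in $O(D)$ rounds. So we may double a guess for $h$, stopping each attempt at its time bound, until the check passes.

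## 4 Constructing Forest-Restricted Hopsets

### 4.1 Overview of the algorithmic framework

Fix a family $\mathcal F$, positive integers $s$ and $L$, and $\varepsilon\in(0,1]$. We use the following terms.

- A walk is **short** if it has at most $s$ hops of $\mathcal F$ and length at most $L$.
- A **strand** is a directed path of length at most $L$. It may have many hops, or be a single vertex.
- A **region** is a connected vertex set.
- A subroutine is **cheap** if it takes $\mathrm{poly}(|\mathcal F|,s,h,\log n,1/\varepsilon)$ steps.

Put
$$\Lambda=\lfloor\log_2n\rfloor+1,\quad \kappa=\lfloor\log_{4/3}n\rfloor+1,\quad \rho=\frac1{10\kappa},\quad \delta=\frac{\varepsilon L}{2\Lambda+5},\quad w^*=\Big\lceil \frac L\delta\Big\rceil+\Lambda+2 .$$
Note that $w^*=O(\varepsilon^{-1}\log n)$.

The construction uses two subroutines. Each performs steps only inside its region, so disjoint regions can be processed simultaneously.

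**Separate** finds a few strands that catch most short walks crossing a balanced partition.

**Lemma 2.** *Given a region $C$, the cheap subroutine `Separate` outputs $\mathrm{poly}(h,\log n)$ strands in $G[C]$, and disjoint subregions of $C$ of size at most $3|C|/4$ each. Any fixed short walk in $G[C]$ meets one of the strands or lies inside a subregion with probability at least $1-5\rho$.*

**Connect** replaces the short walks that leave an ordered set of vertices by walks with few hops.

**Lemma 3.** *Given distinct vertices $q_1,\dots,q_m$ of a region $C$, the cheap subroutine `Connect` outputs $\Lambda w^*$ out-forests in $G[C]$ with the following property. If $G[C]$ has a short walk of length $x$ from $q_i$ to $v$, then for some $j\le i$ there is a walk from $q_j$ to $v$ of length at most $x+(\Lambda+2)\delta$ with at most $2w^*$ hops of the new forests.*

Neither output size depends on $|\mathcal F|$ or $s$. Combining the subroutines therefore resets both parameters.

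**Algorithm Compress:** Run `Separate` on $V$ and recursively on the subregions. There are at most $\kappa$ levels. Partition the vertices of every strand into at most $L/\delta+1$ subpaths of length at most $\delta$. For each subpath $Q$, output $Q$ itself as a forest, and run `Connect` twice in its region:

- with all arcs reversed and the vertices of $Q$ in their order along $Q$;
- with the original arcs and the vertices of $Q$ in the opposite order.

The regions of one level are disjoint, so we unite their corresponding forests. Repeat the whole procedure $O(\log n)$ times independently, and let $\mathcal F'$ be the family of all forests produced.

**Lemma 4.** *`Compress` is cheap, and $|\mathcal F'|\le\mathrm{poly}(h,\log n,1/\varepsilon)$. W.h.p., for every short walk $W$ there is a walk with the same ends, at most $\beta:=4w^*+1$ hops of $\mathcal F'$, and length at most $\ell(W)+\varepsilon L$.*

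*Proof.* The first sentence follows from Lemmas 2 and 3. For each pair $(u,v)$ joined by a short walk, fix such a walk $W$ of minimum length. In one repetition, with probability at least $1-5\rho\kappa=1/2$, the walk $W$ lies in some region and meets a subpath $Q$ of that region at a vertex $q$. So w.h.p. this happens for every pair in some repetition.

The first call to `Connect` gives a walk from $u$ to a vertex of $Q$ no later than $q$. The second gives a walk to $v$ from a vertex of $Q$ no earlier than $q$. Join the two by one hop along $Q$. The total length is at most $\ell(W)+2(\Lambda+2)\delta+\delta=\ell(W)+\varepsilon L$. ∎

*Proof of Theorem 2.* Let $\alpha=2^t$ and $\varepsilon=\eta/(2t+1)$. For $j=0,\dots,t$ we construct a $(2^j,2j\varepsilon)$-hopset $\mathcal F_j$ with hop bound $\beta$. We can take $\mathcal F_0=\emptyset$, since a path of length at most 1 has at most one arc.

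A shortest path of length $x\le2^j$ splits into two shortest paths of length at most $2^{j-1}$ and at most one arc between them. Hence its ends are joined by a walk with at most $2\beta+1$ hops of $\mathcal F_{j-1}$ and length at most $x+2(j-1)\varepsilon2^j\le2^{j+1}$.

Let $\mathcal F_j$ be the output of `Compress` for $\mathcal F_{j-1}$, with $s=2\beta+1$ and $L=2^{j+1}$. It adds error at most $2\varepsilon2^j$, as required. In every call, $s$ and $|\mathcal F_{j-1}|$ are bounded by the same polynomial in $h$, $\log n$, and $1/\varepsilon$. This gives the bound on the number of steps. ∎

### 4.2 Warm-up: releasing vertices from a separator

`Separate` starts with all of $C$ as the separator and gradually releases vertices. This section gives the rule for doing so. It does not use the excluded minor.

**Preliminaries:** A **link** between $u$ and $v$ in a subgraph $H$ is a pair of short walks in $H$, one from $u$ and one from $v$, that end at the same vertex. The walks may be trivial. We read a link from $u$ to $v$, traversing the second walk backwards. Being linked is symmetric, and every initial segment of a link is a link. Let $\sigma(u,v)$ be the least number of consecutive links leading from $u$ to $v$ in $H$.

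We can **grow** a set to all vertices linked to it by applying Lemma 1 twice. First add all vertices reachable from the set by a short walk. Then do the same from the enlarged set with the arcs reversed. Each new vertex keeps the parent given by Lemma 1.

Growing $r$ times from a single vertex yields a rooted tree. Call a path in it *vertical* if it joins a vertex to an ancestor. Every vertical path splits into at most $2r+1$ vertex-disjoint strands, according to the application of Lemma 1 that added each vertex.

A **state** consists of a set $X\subseteq C$, a coloring of $C$, and a marking of each vertex as *alive* or *dead*. It is **valid** if:

- **(V1)** each color appears on at most $|C|/2$ alive vertices outside $X$;
- **(V2)** any two alive vertices linked in $G[C\setminus X]$ have the same color.

Every state with $X=C$ is valid, and enlarging $X$ preserves validity.

**Lemma 5.** *Given a valid state, a set $Z\subseteq X$, and $p\in(0,1/2)$ with $1/p\le\mathrm{poly}(h,\log n)$, the cheap subroutine `Probe`$(Z,p)$ recolors some vertices and kills each vertex with probability at most $3p$. It returns a possibly empty rooted tree $T$ in $G[C\setminus Z]$, each of whose vertical paths splits into at most $k(p)=O(p^{-1}\log(n/p))$ disjoint strands. The new state is valid with $X$ replaced by any $X'\subseteq C$ such that:*

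1. *if $T$ is empty, $X'$ contains $Z$;*
2. *otherwise, $X'$ contains $X\cap V(T)$ and every vertex of $Z$ adjacent to $T$.*

*Proof.* **The subroutine.** Work in $H=G[C\setminus Z]$ and put $R=\lceil p^{-1}\ln(n/p)\rceil$. Every vertex $x$ of $H$ independently draws an integer $e_x\ge 0$ with $\Pr[e_x\ge a]=(1-p)^a$. Say that $x$ *arrives* at $v$ at time $\max(R-e_x,0)+\sigma(x,v)$. Call $v$ **settled with center $x$** if $x$ arrives at $v$ at least two time units before every other vertex. Kill the unsettled vertices of $H$.

If no center has more than $|C|/2$ settled vertices, color each settled vertex by its center and return the empty tree. Otherwise let $c$ be that center and let $U$ be its set of settled vertices. Give all of $C\setminus U$ one fresh color, and return the tree obtained by growing $R+1$ times from $c$. Thus $k(p)=2R+3$.

**Implementation.** The first arrival at any vertex occurs by time $R$. For each bit position of the IDs and each bit value, grow for $R+1$ time units from the vertices with that bit value, adding each vertex at its start time. A vertex is settled exactly when, at every position, the first arrivals for the two values differ by at least two. The earlier values spell out its center. Bitwise majority votes, followed by one count, find $c$ if it exists.

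**Probability of death.** Fix $v$. For each $x$ with $\sigma(x,v)<\infty$, let $Y_x=e_x-\sigma(x,v)$. By memorylessness,
$$\Pr\Big[Y_x\ge\max_{x'\ne x}Y_{x'}+2\Big]\ \ge\ (1-p)^2\,\Pr\Big[Y_x\ge\max_{x'\ne x}Y_{x'}\Big].$$
As $x$ varies, the events on the left are disjoint and those on the right cover all outcomes. Moreover, some $e_x$ exceeds $R$ with probability at most $n(1-p)^R\le p$. So $v$ is settled with probability at least $(1-p)^2-p\ge1-3p$.

**Validity.** Arrival times change by at most one across a link of $H$. Hence two settled vertices linked in $H$ have the same center. This proves (V1) and (V2) when $T$ is empty.

Suppose $T$ is nonempty. Each $u\in U$ has $\sigma(c,u)\le R$, so $T$ contains $U$ and every vertex linked to $U$ in $H$. The fresh color appears on fewer than $|C|/2$ vertices. Old colors survive only on $U$, and $U\setminus X'\subseteq U\setminus X$. This gives (V1).

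For (V2), take a link that avoids $X'$ and has alive ends $u,v$. If neither end is in $U$, both have the fresh color. So assume $u\in U$. The longest initial segment of the link that avoids $Z$ lies in $V(T)$. The next vertex, if there were one, would belong to $Z$ and be adjacent to $T$, and would therefore be in $X'$. Thus the entire link lies in $V(T)$, and so it avoids $X$. The vertex $v$ is settled and linked to $u$ in $H$, so $v\in U$. Both ends kept their old colors, which agree by (V2) for the old state. ∎

### 4.3 The Separate subroutine

**Preliminaries:** Set
$$p_1=\frac{\rho}{6h\Lambda},\qquad k=k(p_1),\qquad N=2h(1+hk),\qquad N'=h(N+1),\qquad p_2=\frac{\rho}{6hN'^2\Lambda}.$$
All of $1/p_1$, $k$, $N$, $N'$, and $1/p_2$ are $\mathrm{poly}(h,\log n)$.

We maintain a valid state. Between phases, $X$ is the union of a **permanent set** $S$, stored as a list of strands, and $M$ pairwise disjoint strands called **parts**. Parts may intersect $S$. Initially all vertices are alive, $S$ is empty, and every vertex of $C$ is a part.

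**Outline of the subroutine:** While $M>N$, we run a phase that halves $M$ and adds few strands to $S$. A phase first *gathers* the parts into few groups by sweeping, and then *releases* all but at most $h$ of the groups.

A **group** is a connected vertex set, partitioned into strands. Its **weight** is the number of the phase's parts that it contains. Groups are pairwise disjoint, and each is *open* or *closed*. At the start of a phase, every part is an open group. During the phase, $X$ is the union of $S$ and all groups.

**A detailed description of gathering:** Let $\theta=M/N>1$. Perform the following sweep $h$ times.

1. Let $Z$ be the union of the closed groups, and obtain $T$ from `Probe`$(Z,p_1)$. Discard the open groups that are disjoint from $T$. If $T$ is empty, the sweep ends.
2. Form a tree $T'$ whose nodes are the open groups and the remaining vertices of $T$. The latter are called *plain* and have weight zero. In each node, choose a vertex of $T$ with the fewest ancestors in $T$. The node containing the $T$-parent of this vertex, if there is one, is the parent in $T'$.
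3. Process $T'$ from the leaves to the root. The **load** of a node is its weight plus the loads of its usable children. A node is **unusable** if its load exceeds $\theta$ or if it is the root.
4. Make each unusable node a closed group. Extend each usable open group by its **run**, the maximal sequence of usable plain nodes directly above it. In each component of $T'$ minus the unusable nodes, merge the extended groups into one open group.

The graph $T'$ is a tree because the depth of the chosen vertex strictly decreases from a node to its parent. Item 1 keeps $Z$ and $X\cap V(T)$, and the other items only enlarge $X$. So the state remains valid by Lemma 5.

**Lemma 6.** *Gathering is cheap. It leaves at most $N'^2$ groups, each consisting of at most $M/(2h)$ strands.*

*Proof.* **Closed groups.** In one sweep, the loads of different unusable nodes count disjoint sets of parts. So at most $M/\theta=N$ nodes have load above $\theta$. Counting the root as well, the $h$ sweeps close at most $N'$ groups.

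**Open groups.** A group formed by merging is connected and contains the top node of its component. The parent of that node is closed in the same sweep. Closed groups never change, and later trees avoid them. Hence every group still open after $h$ sweeps is adjacent to $h$ distinct closed groups.

Go through the open groups and assign to each a pair of closed groups that are both adjacent to it, never using the same pair twice. Suppose this fails for some group. Then all pairs among $h$ of its closed neighbors have been assigned to distinct open groups. Contracting each of those open groups into one member of its pair gives a $K_h$ minor, a contradiction. So there are at most $\binom{N'}2$ open groups, and at most $N'^2$ groups in all.

**Strands.** A merged group's weight is the load of a usable node, so all weights stay at most $\theta$. Every run is a vertical path of $T$, and runs that meet continue together. Assign each plain vertex on a run to the group of smallest ID whose run contains it. Each group then receives an initial segment of its run, which splits into at most $k$ strands.

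Open groups have weight at least one. By induction, an open group of weight $\omega$ has at most $\omega(1+rk)$ strands after $r$ sweeps. A closed group is a former open group or a single vertex. So every group has at most $\theta(1+hk)=M/(2h)$ strands.

**Implementation.** The tree $T'$ may be deep, so we carry out item 3 by repeating the following $N$ times on a copy of the weights. Compute subtree sums, mark the lowest nodes whose sum exceeds $\theta$, and set the weights in their subtrees to zero. This marks exactly the nodes of load above $\theta$, at least one per repetition until none is left. Items 2 and 4 need $O(1)$ aggregations over groups, ancestors, and descendants. ∎

**A detailed description of releasing:** While there are at least $h$ groups, choose $h$ of them, $Y_1,\dots,Y_h$. Obtain $T$ from `Probe`$(S\cup Y_1\cup\dots\cup Y_h,\ p_2)$ and distinguish three cases.

1. If $T$ is empty, discard all other groups and stop releasing.
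2. If $T$ is nonempty and some $Y_j$ is not adjacent to it, discard $Y_j$ and return to the start of the loop.
3. Otherwise, choose in $T$ a neighbor of each $Y_j$. The union of the $h$ paths from these vertices to the root is a **hub**. Add its at most $hk(p_2)$ strands to $S$, and probe again with the same $Y_1,\dots,Y_h$.

Each case preserves validity by Lemma 5. The strands of the surviving groups become the parts of the next phase.

**Lemma 7.** *Releasing makes at most $hN'^2$ probes and leaves at most $M/2$ parts.*

*Proof.* Consider the hubs found for one choice of $Y_1,\dots,Y_h$. Each is connected and adjacent to every $Y_j$. It is disjoint from the $Y_j$ and from earlier hubs, because the probe excluded them. Thus $h$ hubs would give a $K_{h,h}$ minor, and contracting a perfect matching would give $K_h$. So each choice involves at most $h$ probes.

Each choice discards a group or stops the loop, so there are at most $N'^2$ choices. At most $h$ groups survive, and by Lemma 6 they contain at most $M/2$ strands. ∎

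*Proof of Lemma 2.* By Lemma 7 there are at most $\Lambda$ phases. Afterwards $X$ is the union of at most $N+\Lambda h^2N'^2k(p_2)=\mathrm{poly}(h,\log n)$ strands, which we output. Every probe uses fresh randomness, so any fixed vertex dies with probability at most
$$\Lambda\,(3hp_1+3hN'^2p_2)=\rho .$$
If more than $|C|/4$ vertices are dead, we output no subregions. By Markov's inequality this has probability at most $4\rho$.

Otherwise, for each color $a$, let $V_a$ be the set of vertices reachable by a short walk in $G[C\setminus X]$ from an alive vertex of color $a$. These sets are disjoint by (V2). In particular, every alive vertex of $V_a$ has color $a$, so (V1) gives $|V_a|\le|C|/2+|C|/4$. One application of Lemma 1 finds all the sets: lengths are integers, so colors can be encoded as initial labels in $[0,1)$. We output the connected components of the graphs $G[V_a]$ as the subregions.

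Finally, take a short walk in $G[C]$. Its first vertex is dead with probability at most $\rho$. If that vertex is alive and the walk avoids $X$, then the walk lies in one set $V_a$, because all its prefixes are short. The total failure probability is at most $5\rho$. ∎

### 4.4 The Connect subroutine

The useful walks from different vertices $q_j$ may cross, so they need not fit into one forest. We split them into stretches according to how far they have traveled. At each stage, every vertex serves only one interval of indices.

**Preliminaries:** All walks in this section lie in $G[C]$. Put $\tau=\delta/s$. The **toll** of an arc $(u,v)$ in a forest $F\in\mathcal F$ is
$$\big|\lfloor\mathrm{dep}_F(u)/\tau\rfloor-\lfloor\mathrm{dep}_F(v)/\tau\rfloor\big|.$$
The **price** of a hop in $F$ is one plus the sum of its tolls. An arc of length $x$ used on its own has price $1+\lfloor x/\tau\rfloor$. Tolls telescope, so every hop $P$ satisfies
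$$\ell(P)/\tau\le\mathrm{price}(P)\le\ell(P)/\tau+2.\tag{2}$$
The price of a walk, with a given division into hops, is the sum of their prices. Cutting a walk at a vertex raises the total price by at most one.

Let $a_t(z)$ be the least $j$ such that some walk from $q_j$ to $z$ has price at most $t$, or $\infty$ if there is none. Let $a_{t,F}(z)$ be the same quantity for walks whose last hop lies in $F$, where we allow an empty last hop of price one. We have $a_0(q_j)=j$, and all other values for $t=0$ are $\infty$. For $t=1,\dots,sw^*$ these values are computed cheaply as follows.

- To obtain $a_{t,F}(z)$, take the minimum of $a_{t-1}(z)$ and all $a_{t-e,F}(z')$, over arcs $(z',z)$ of $F$ with toll $e\in[1,t]$. Then propagate minima along the arcs of $F$ with toll zero, which is one step.
- To obtain $a_t(z)$, take the minimum of $a_{t-1}(z)$, all $a_{t,F}(z)$, and all $a_{t-e}(z')$ over single arcs $(z',z)$ of price $e\le t$.

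Write $A_w(z)=a_{ws}(z)$. A **block** of size $2^\lambda$ is an interval of indices of the form $\{c2^\lambda+1,\dots,(c+1)2^\lambda\}$.

**A detailed description of the subroutine:** Do the following for each $\lambda\in\{0,\dots,\Lambda-1\}$. When $A_w(z)$ is finite, let $I_w(z)$ be the block of size $2^\lambda$ that contains it. Set $\varphi_0=0$ on $q_1,\dots,q_m$ and $\varphi_0=\infty$ elsewhere. For $w=1,\dots,w^*$:

1. Let $\psi_w(z)$ be the minimum of $\varphi_{w'}(z')+\ell(z',z)$ over all $w'<w$ and all arcs $(z',z)$ with $I_{w'}(z')=I_w(z)$.
2. Let $H_w$ consist of the arcs whose two ends have the same block $I_w$. Apply Lemma 1 to $\psi_w$ in $H_w$, with $sw^*$ hops. Call the resulting labels $\varphi_w$, and output the resulting forest.

*Proof of Lemma 3.* The subroutine is cheap and outputs $\Lambda w^*$ forests. Induction on $w$ gives the following, since each stage appends one arc and one forest path.

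> (∗) If $\varphi_w(z)$ is finite, then for some $j\in I_w(z)$ there is a walk from $q_j$ to $z$ of length at most $\varphi_w(z)$ with at most $2w$ new hops.

Consider a short walk of length $x$ from $q_i$ to $v$. By (2), its price is at most $sw_0$, where $w_0=\lceil x/\delta\rceil+2$. Therefore
$$i\ge A_{w_0}(v)\ge A_{w_0+1}(v)\ge\dots\ge A_{w_0+\Lambda}(v).$$
The set $\{1,\dots,i\}$ is a disjoint union of at most $\Lambda$ blocks. So one of these blocks, $I$, contains two consecutive terms $A_w(v)$ and $A_{w+1}(v)$, with $w\le w_0+\Lambda-1$. Consider the iteration with $2^\lambda=|I|$.

Let $W$ be a walk of price at most $ws$ from $q_{A_w(v)}$ to $v$. By (2),
$$\ell(W)\le w\delta\le x+(\Lambda+2)\delta .$$
For an occurrence of a vertex $z$ on $W$, let $y$ be the price of the prefix ending there, and put $r=\lceil y/s\rceil\le w$. We claim that $I_r(z)=I$.

The prefix shows that $A_r(z)\le A_w(v)$. Conversely, take a walk of price at most $rs$ from $q_{A_r(z)}$ to $z$, and append the rest of $W$. Its price is at most $rs+(ws-y+1)\le(w+1)s$. Hence $A_{w+1}(v)\le A_r(z)$. Both bounds lie in the interval $I$, which proves the claim.

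The value $r$ never decreases along $W$, and it is zero only at the start. Each maximal stretch of $W$ with a fixed $r\ge1$ lies in $H_r$ and has at most $sw^*$ hops. The arc entering the stretch is among those considered in item 1. By induction over the stretches, $\varphi_r(z)$ is at most the length of the prefix ending at $z$.

At the last vertex we get $\varphi_r(v)\le\ell(W)$ and $I_r(v)=I\subseteq\{1,\dots,i\}$. Now (∗) gives the required walk. ∎
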